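\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ext}{\mathrm{extreme}}
\newcommand{\tang}{\mathrm{tangent}}
\newcommand{\stab}{\mathrm{stab}}
\newcommand{\oP}{\overline{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{Dynamic Planar Convex Hulls:\\
Logarithmic Worst-Case Updates and Logarithmic Line Stabbing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the convex hull of $n$ points in the plane under insertions and
deletions. We give the first data structure with optimal $O(\log n)$
\emph{worst-case} update time and polylogarithmic query time. It answers
extreme-point and tangent queries in $O(\log n\log^{(i)}n)$ time, where
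$\log^{(i)}$ is the logarithm iterated any constant number $i$ of times. The
factor $\log^{(i)}n$ can be moved from the queries to the updates. We also give
the first data structure with $O(\log n)$ amortized update time that finds the
hull edges crossed by a query line in optimal $O(\log n)$ expected time. All our
data structures use linear space.
\end{abstract}

\section{Introduction}
The dynamic convex hull problem is to store a set $P$ of $n$ points in the
plane, subject to insertions and deletions, so that questions about its hull can
be answered quickly. By symmetry it suffices to treat the upper hull. Throughout,
``above'' means strictly above. The queries are:\\
- $\ext(a)$ returns the leftmost point of $P$ that maximizes $y-ax$.\\
- $\tang(z)$ is given a point $z$ on some non-vertical line that has no point of
$P$ above it. It returns a point $q\in P$ to the right of $z$ that maximizes the
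slope of $zq$, and the symmetric point on the left, when these exist. For a hull
vertex $z$ they are its two neighbors.\\
- $\stab(\ell)$ returns the hull edges that meet a line $\ell$.\\
The last query is called a line-stabbing or bridge query. In the dual plane it
includes linear programming over a dynamic envelope of lines. It is harder than
the other two because it is not decomposable: the answer for a union of sets is
not determined by the answers for the parts.

Overmars and van Leeuwen~\cite{OvL81} answered all three queries in $O(\log n)$
time with $O(\log^2n)$ worst-case update time. As far as we know, this bound from
1981 is the best published worst-case update time for any polylogarithmic query
time. Later improvements are amortized. Chan~\cite{Chan01} obtained
$O(\log^{1+\varepsilon}n)$, which was reduced to $O(\log n\log\log n)$
in~\cite{BJ00,KTT01} and to $O(\log n)$ by Brodal and Jacob~\cite{BJ02}. These
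structures answer $\ext$ and $\tang$ in $O(\log n)$ time. Brodal and Jacob also
proved that $\ext$ needs $\Omega(\log n)$ time, and that insertions need
$\Omega(\log n)$ time whenever queries take $O(n^{1-\varepsilon})$ time. For
$\stab$, Chan obtained $O(\log^{3/2}n)$ query and amortized update
time~\cite{Chan01}. He later improved both bounds to
$2^{O(\sqrt{\log\log n\log\log\log n})}\log n$ using
randomization~\cite{Chan12}. Recent accounts of the area can be found
in~\cite{BBW24,HRR26}. Two questions were left open, and they form Problem~12 of
the Open Problems Project~\cite{TOPP}. Can a logarithmic bound be achieved in the
worst case? Can logarithmic bounds, even amortized ones, be achieved for line
stabbing?

In this paper we answer the second question affirmatively, with a Las Vegas query
algorithm. Random bits are used only inside a query, so the bound also holds
against an adaptive adversary. For the first question we obtain $O(\log n)$
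worst-case time for either updates or queries, and $O(\log n\log^{(i)}n)$ for the
other, where $i$ is any constant. We do not obtain $O(\log n)$ worst-case time for
both in a single structure. The results are compared in Table~\ref{tab:res}. Our
model is the real RAM with unit-cost arithmetic. We assume general position: at
any time the points have distinct abscissas and no three are collinear.

\begin{table}[tb]
\centering
\begin{tabular}{|l|c|c|c|c|}\hline
Ref. & Extreme, Tangent & Stab & Insert/Delete & \\ \hline\hline
\cite{OvL81} & $\log n$ & $\log n$ & $\log^2n$ & W\\ \hline
\cite{Chan01} & $\log n$ & -- & $\log^{1+\varepsilon}n$ & A\\ \hline
\cite{Chan01} & -- & $\log^{3/2}n$ & $\log^{3/2}n$ & A\\ \hline
\cite{BJ02} & $\log n$ & -- & $\log n$ & A\\ \hline
\cite{Chan12} & -- & $\gamma\log n$ (E) & $\gamma\log n$ (E) & A\\ \hline\hline
New & $\log n$ & $\log n$ (E) & $\log n$ & A\\ \hline
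New & $\log n\log^{(i)}n$ & $\log n\log^{(i)}n$ (E) & $\log n$ & W\\ \hline
New & $\log n$ & $\log n$ (E) & $\log n\log^{(i)}n$ & W\\ \hline
\end{tabular}
\caption{Earlier and new asymptotic bounds. W and A mark worst-case and amortized
updates, and (E) marks expected time. A dash means that the quoted result does
not concern that query. Here $\gamma=2^{O(\sqrt{\log\log n\log\log\log n})}$.}
\label{tab:res}
\end{table}

Our handling of updates draws on the method by which Munro and Nekrich~\cite{MN15} obtained
worst-case updates for compressed sequences. They use an expensive fully-dynamic
structure only for a small part of the data, and this part receives all new
elements. The bulk stays in static pieces with lazy deletions, a sparse sample
gives approximate answers, and the pieces are re-built one at a time in the
background. We likewise buffer new points, delete lazily, and re-build the nodes
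of a search tree in the background. In this tree we replace the bridges of~\cite{OvL81} by \emph{cuts}. A cut is a
halfplane with many witness points on both sides of a vertical line, so it remains
useful for many updates. Different cuts of a node have different witnesses. Hence
a deletion weakens only one cut per node, although a node has polylogarithmic
degree.

Several other ideas are borrowed. Bootstrapping through secondary structures of
polylogarithmic size comes from~\cite{Chan01,BJ02}. Keeping many shallow points in
order to survive deletions is the principle behind~\cite{AM95,Chan10}. We also use
simplicial partitions~\cite{Mat92}, parametric search~\cite{Meg83}, greedy
scheduling~\cite{DS87,LO88,Adler03}, and iterative reweighting~\cite{Cla95}.

In Section~\ref{sec:tree} we define the tree and answer $\ext$ and $\tang$
queries. Section~\ref{sec:red} describes updates; it reduces the problem on $n$
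points to the same problem on polylogarithmically many points. We iterate this
reduction in Section~\ref{sec:worst}. Line stabbing is the subject of
Section~\ref{sec:stab}. Auxiliary lemmas are proved in the appendix.

\section{Tree with Cuts}
\label{sec:tree}
We first assume that $P$ is initially empty and undergoes at most $N$ updates,
where $N$ exceeds a sufficiently large constant. Let
\[
L=\lceil\log N\rceil,\qquad d=L^3,\qquad k=L^{\kappa},\qquad K=2kL^7 .
\]
The constant $\kappa$ is fixed in Section~\ref{sec:cut}. Let $\cD$ be any dynamic
data structure for $\ext$ and $\tang$ queries. It will be used only on sets of at
most $K$ points.

Most of the work is done by a background process that is at most $2k$ updates
behind. We denote its version of the point set by $\oP$. Points of $P$ that have
not yet entered $\oP$ are kept in a \emph{buffer}. A point that is deleted and
inserted again is regarded as a new point.

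The plane is divided into vertical slabs, which are the leaves of a B-tree. An
internal node has between $d$ and $2d$ children; the root may have as few as two.
The number of levels is at most $h=O(L/\log L)$. The slab of a node is the union
of the slabs of its children. A boundary $x=s$ between consecutive children of $u$
is a \emph{separator} of $u$. Its two \emph{sides} are $x\le s$ and $x>s$.

Every separator of $u$ owns some halfplanes, which we call \emph{cuts} of $u$. A
\emph{side cut} is one of the two sides of its separator. A \emph{line cut} is the
region above a non-vertical line. Cuts are added over time and remain as long as
$u$ exists. A point of $\oP$ in the slab of $u$ is \emph{fresh} for $u$ if it lies
in no cut of $u$. When a cut is added, the fresh points that it contains become
its \emph{witnesses}. Thus a point is a witness of at most one cut of $u$. Some
cuts are designated as \emph{live}.

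Every node $u$ has a \emph{list} $S_u$ of points of $\oP$ from its slab. We
maintain the following invariants.
\begin{itemize}
\item[(I1)] The list of a leaf contains all points of $\oP$ in its slab. The list
of an internal node contains all points of $\oP$ in its slab that are not fresh.
\item[(I2)] Every separator has a live cut. A live line cut has at least $3k$
witnesses in $\oP$ on each side of its separator.
\item[(I3)] Every list has at most $K$ points, and every node has fewer than $L^7$
cuts.
\end{itemize}
One leaf at a time may have its points divided between two lists. Whenever we
examine this leaf, we examine both lists.

For an internal node $u$ we store $S_u\cap P$ in an instance of $\cD$. For the
leaves and the buffer we use the structure of~\cite{OvL81}, which has query time
$O(\log L)$ and update time $O(\log^2L)$ on such sets. A query on a list always
refers to its points that are in $P$, and the buffer counts as a list. Each $S_u$
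is also kept in a search tree ordered by abscissa and in the structure of
Section~\ref{sec:summary}. Both are updated in $O(\log L)$ time.

We identify a non-vertical line with its linear function.
\begin{lemma}
\label{lem:nav}
Let $\tau$ be a non-vertical line with no point of $P$ above it, and let $\mu$ be
the line of a live cut at a separator $s$ of $u$. Then $\tau(s)>\mu(s)$. Suppose
that $q\in P\cap\tau$ is in the slab of $u$, but neither in $S_u$ nor in the
buffer. Then $q$ is not above $\mu$, the slopes of $\tau$ and $\mu$ differ, and
$q$ is on the left side of $s$ if and only if $\tau$ has the larger slope.
\end{lemma}
\begin{proof}
At most $2k$ points of $\oP$ are missing from $P$. By (I2), $P$ has a point above
$\mu$ on each side of $s$. Neither point is above $\tau$, so $\tau(s)>\mu(s)$. By
(I1), $q$ is not above $\mu$. Hence $\tau-\mu$ strictly decreases from $s$ towards
$q_x$.
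\end{proof}

\paragraph{Queries.}
A \emph{descent} walks from the root to a leaf. In each node it selects a child by
binary search on the separators, using one live cut of each separator it examines.
At a side cut it moves to the opposite side. At a line cut it follows a rule that
depends on the query; if the rule gives no answer, it moves arbitrarily. A descent
makes $O(h\log d)=O(L)$ steps. It \emph{collects} the buffer and the $O(h)$ lists
on its path.

Suppose that we look for a point $q\in P$. Assume that the rule gives the side of
$q$ whenever $q$ is in the slab of the current node and in no list collected so
far. Under the same condition the moves at side cuts are correct by (I1). So the
descent either collects $q$ early or reaches the leaf of $q$. In both cases $q$ is
in a collected list.

For $\ext(a)$ we move left if $a$ exceeds the slope of $\mu$, and right otherwise.
This is correct by Lemma~\ref{lem:nav}.

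For $\tang(z)$, let $q$ be the answer on the right and let $\tau$ be the line
$zq$. No point of $P$ is above $\tau$. If $z$ is not above $\mu$, then $\tau-\mu$
is positive at $s$ and non-positive at both $z_x$ and $q_x$, so we move to the side
of $z$. If $z$ is above $\mu$, then $\tau-\mu$ decreases from $z_x$ to $q_x$, so we
move right. The left answer is symmetric.

We finish by asking the same query on all collected lists and returning the best
result. This takes $O(L)$ time plus $O(h)$ queries on $\cD$. We can also test
whether an arbitrary point $z$ is below the hull. We run $\tang(z)$ within its
time bound and check the resulting lines with $\ext$. For $n\ge2$, the point $z$
is below the hull exactly when no supporting line is obtained.

\section{Reduction to Small Sets}
\label{sec:red}
We need two lemmas. The first is proved in Section~\ref{sec:cut} and the second in
Section~\ref{sec:game}.

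\begin{lemma}
\label{lem:cut}
Let $s$ be a separator of a node $u$. Suppose that (I1) and (I3) hold, and that
(I2) holds in all proper descendants of $u$. In $O(k\log L)$ time we can find one
of the following and report its fresh points: a side of $s$ with at most $12k$
fresh points, or the region above a line with between $7k$ and $11k$ fresh points
on each side of $s$.
\end{lemma}

\begin{lemma}
\label{lem:game}
Consider at most $N$ non-negative variables at a time. Variables are created with
value $0$ and may be dropped at any time. A step first increases the variables by
a total of at most $1$. It then takes a largest variable $x$ and either drops it or
lowers it to at most $\max(0,x-2)$. Then no variable ever exceeds $L+3$.
\end{lemma}

To \emph{add a cut} at $s$, we apply Lemma~\ref{lem:cut} and insert the reported
points into $S_u$ unless they are already there. Their entries in $S_u$ receive a
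pointer to the new cut. Only then is the cut made visible to queries. This costs
$O(k\log L)$ time and at most $22k$ updates of $\cD$.

The \emph{reserve} of a new line cut is $4k$. While positive, it decreases by one
whenever a witness leaves $\oP$. A side cut has infinite reserve. A cut is live if
its reserve is positive, which gives the second part of (I2). Each separator keeps
its live cuts in a linked list. Its reserve is the sum of their reserves.

A separator becomes \emph{ready} when its reserve first reaches $3kL$. From then on
its \emph{deficit} is $\max(0,3kL-\text{reserve})$. A node is attached to a parent,
or made the root, only after all its separators are ready. Besides the nodes of
the tree there are at most two \emph{new} nodes on each level. They have disjoint
slabs and are not yet used by queries.

\paragraph{Updates.}
An inserted point is put into the buffer. A deleted point is marked and is removed
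at once from every hull structure that contains it. We find these structures by
searching the lists of the nodes, at most two per level, whose slabs contain the
point. A marked point is never inserted into a hull structure. It stays in the
lists until the background process reaches its deletion.

The updates are grouped into batches of $k$. While one batch arrives, the
background process executes a \emph{round} for the previous batch.
\begin{description}
\item[Step 1] Apply the $k$ updates to $\oP$ in order. An inserted point is added
to the list of every node, new or not, whose slab contains it. It then joins $\oP$
and leaves the buffer. A deleted point is removed from all lists, and the reserves
of the cuts that it witnesses are decreased. This preserves (I1).
\item[Step 2] On each level that has a ready separator, add a cut at a ready
separator of largest deficit.
\item[Step 3] Continue re-building as described next. This adds at most one cut and
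moves at most $4k$ points between two leaf lists.
\end{description}

\paragraph{Re-Building Nodes.}
To \emph{build} a node over a given sequence of children, we create it with an
empty list and no cuts. We then treat its separators in turn, adding one cut per
round until the separator is ready. Its reserve gains at least $4k$ and loses at
most $k$ per round. So a separator needs at most $L$ rounds, and a node needs at
most $2L^4$ rounds.

The \emph{load} of an internal node is the number of points it has received in
Step~1, plus $22k$ for each of its cuts. The load bounds the size of the list.
Rounds are grouped into \emph{phases} of $L^5$ rounds. A phase does two jobs.

First, we take the internal node that has gained the most load since the end of the
phase in which it was created. We build a replacement over the same children and
substitute it for the old node. This is finished in the first half of the phase.

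Second, we take a largest leaf at the start of the phase. If it has more than
$2kL^5$ points, we divide its slab so that exactly $2kL^5$ points are on the left.
In the first half of the phase these points are moved to a second list, $4k$ per
round. Arriving points are sent to the list of their side. In the second half we
perform the corresponding B-tree insertion by path copying. That is, going up from
the two halves of the leaf, we build a replacement for each ancestor. We build two
replacements when there would be $2d+1$ children, and a further root when the root
splits. This takes at most $(2h+1)\cdot2L^4<L^5/3$ rounds. Meanwhile the old parent
regards the two halves as one leaf. At the end we switch to the new root and
discard the old ancestors.

\paragraph{Analysis.}
We apply Lemma~\ref{lem:game} three times. At most one leaf is added per phase, so
there are fewer than $N$ nodes and fewer than $N$ separators at any time.

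Fix a level, and let the variables be the deficits of its ready separators divided
by $2k$. A deleted point is a witness of at most two cuts on this level. Hence
Step~1 adds at most $1$ in total, and Step~2 lowers a largest variable as required.
So the reserve of a ready separator is always at least $3kL-2k(L+3)>0$. This proves
the first part of (I2) for every node that has a parent or is the root.

The total load grows by at most $2hk+22k(h+1)\le kL$ per round, and so by at most
$kL^6$ per phase. Let the variable of a node be the load gained since the end of
its first phase, divided by $kL^6$. A step is now a phase, and we drop the variable
when the node is selected for replacement. Counting also the first and last phases
of the node, its load is at most $(L+5)kL^6\le K$. In particular it has at most
$K/22k<L^7$ cuts.

For a leaf with $m$ points, use the variable $\max(0,m/(kL^5)-2)$. We count a leaf
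as two leaves as soon as its slab is divided. A phase adds at most $1$ in total. A
division creates a variable of value $0$ and lowers the largest variable as
required. So a leaf list has $O(kL^6)\le K$ points. This proves (I3).

Deficits, loads and sizes are integers bounded by $K$. We group items of equal
value and keep the groups in a search tree. A value can then be changed, or a
maximum found, in $O(\log L)$ time. A round therefore takes
$O(kh\log L+k\log^2L)=O(kL)$ time and $O(kh)$ updates of $\cD$. Each update of $P$
advances the round by $O(L)$ time and $O(h)$ updates of $\cD$, enough to finish it
within the batch. We never interrupt the insertion, removal or move of a single
list entry. The computation of Lemma~\ref{lem:cut} can be interrupted anywhere,
because it reads only data that the background process alone modifies.

\paragraph{Space Usage.}
There are $O(1+N/(kL^5))$ leaves. Each takes $O(k)$ space plus constant space per
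point, so the leaves take $O(N)$ space. There are $O(h+N/(kL^8))$ internal nodes,
and their lists hold $O(hK+N/L)=O(N/L)$ points. The memory of discarded nodes is
released in the background, as fast as new memory is allocated.

\medskip
We remove the bound $N$ by incremental global rebuilding~\cite{Ov83}. A new copy
with $N=\Theta(n)$ is filled by $O(1)$ operations per update, and it replaces the
old copy after $\Theta(n)$ updates. Sets of constant size are stored as
in~\cite{OvL81}.

We call a data structure \emph{transparent} if $\ext(a)$ accesses $a$ only by
comparing it with numbers that are computed without arithmetic on $a$. Comparing
$y-ax$ for two points is a test of this kind. The structure of~\cite{OvL81} is
transparent, and so are our descents. We have proved the following.

\begin{lemma}
\label{lem:red}
There is a constant $C$ with the following property. Given $\cD$, we can maintain
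$n$ points so that an update takes $O(\log n)$ worst-case time plus
$O(\log n/\log\log n)$ updates on instances of $\cD$. An $\ext$ or $\tang$ query
takes $O(\log n)$ worst-case time plus $O(\log n/\log\log n)$ queries on these
instances. Each instance has at most $\log^Cn$ points, and together they have
$O(n/\log n)$ points. The rest of the structure takes $O(n)$ space. If $\cD$ is
transparent, so is the new structure.
\end{lemma}

\section{Data Structures with Worst-Case Bounds}
\label{sec:worst}
In this section $\log x$ means $\max(1,\log_2x)$. Suppose that an update, or a
query, of $\cD$ takes time at most $f(n)\log n$, where $f\ge1$ is non-decreasing.
After we apply Lemma~\ref{lem:red}, the same operation takes time
\[
O(\log n)+O\Bigl(\frac{\log n}{\log\log n}\Bigr)\cdot f(\log^Cn)\cdot C\log\log n
\;\le\;c\,f(\log^Cn)\log n
\]
for an absolute constant $c$.

Let $g(n)=\log^Cn$, and choose a constant $c_1\ge1$ with $C(1+\log c_1)\le c_1$. By
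induction the $i$-th iterate satisfies $g^{(i)}(n)\le(c_1\log^{(i)}n)^C$.

Let $\cA_1$ be the structure of~\cite{OvL81}. Let $\cB_1$ be a balanced search tree
that answers queries by examining all points. We obtain $\cA_{i+1}$ and $\cB_{i+1}$
by applying Lemma~\ref{lem:red} to $\cA_i$ and $\cB_i$. For constant $i$, the
structure $\cA_i$ has query time $O(\log n)$ and update time
\[
O\bigl(\log n\cdot\log g^{(i-1)}(n)\bigr)=O(\log n\log^{(i)}n).
\]
The structure $\cB_{i+2}$ has update time $O(\log n)$ and query time
\[
O\bigl(\log n\cdot g^{(i+1)}(n)\bigr)=O(\log n\log^{(i)}n).
\]
We may also continue the recursion until the sets have constant size. Its depth is
then $O(\log^*n)$, and each level costs a factor $c$. The space is linear in all
cases, because the total number of stored points decreases geometrically with the
depth.

\begin{theorem}
\label{thm:worst}
Let $i\ge1$ be a constant. There are deterministic transparent $O(n)$-space data
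structures for $\ext$ and $\tang$ queries with each of the following worst-case
bounds:
\begin{itemize}
\item[(a)] updates in $O(\log n)$ time and queries in $O(\log n\log^{(i)}n)$ time;
\item[(b)] updates in $O(\log n\log^{(i)}n)$ time and queries in $O(\log n)$ time;
\item[(c)] updates and queries in $2^{O(\log^*n)}\log n$ time.
\end{itemize}
\end{theorem}

\section{Line-Stabbing Queries}
\label{sec:stab}
We now answer $\stab(\ell)$ on the tree of Section~\ref{sec:tree}. Let $Q$ be the
query time of $\cD$ on $K$ points. Next to every instance of $\cD$ we keep the same
points in the structure of Theorem~\ref{thm:worst}(a). This adds
$O(h\log L)=O(L)$ time per update. Every list now has a transparent structure with
$O(\log^2L)$ query time. We show that $\stab$ takes $O(L+hQ)$ expected time.

If $\ell$ is vertical, let $A$ be the open halfplane to its left, let $e$ be the
leftmost point of $P$, and let $J=\mathbb{R}$. If $\ell$ has slope $m$, let $A$ be
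the region above it, let $e=\ext(m)$, and let $J=(-\infty,m)$. In the second case
we look for the crossing to the right of $e$; the other crossing is symmetric. Let
$e'$ be the rightmost point of $P$. The leftmost and rightmost points are obtained
from a search tree on $P$.

We may assume that $e\in A$ and $e'\notin A$, since otherwise this part of the hull
at most touches $\ell$ at $e$ or along an edge incident to $e$. Edges at a vertex
on $\ell$ are found by a $\tang$ query. It remains to find the hull edge $pq$ with
$p\in A$, $q\notin A$ and $p_x<q_x$. Let $\tau$ be its line, let $a^*\in J$ be its
slope, and let $z=\tau\cap\ell$. Then $p_x<z_x\le q_x$.

For a line $\mu$ with slope in $J$, let $t(\mu)$ be the ordinate of $\mu\cap\ell$
if $\ell$ is vertical, and its abscissa otherwise. Put $t^*=t(\tau)$. Let $t_r(a)$
be the value of $t$ for the line of slope $a$ through a point $r$. For the vertical
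line $x=x_0$ and for a line of slope $m$ we have, respectively,
\[
t_r(a)=r_y+a(x_0-r_x)\qquad\text{and}\qquad
t_r(a)=r_x+\frac{r_y-\ell(r_x)}{m-a}.
\]
So $t_r$ is strictly increasing on $J$ if $r\in A$, and non-increasing otherwise. A
point $r$ is above a line $\mu$ of slope $a\in J$ if and only if $t_r(a)>t(\mu)$.
In particular $t_r(a^*)\le t^*$ for all $r\in P$, and $z$ is above $\mu$ if and
only if $t^*>t(\mu)$.

We can afford only $O(1)$ queries on each list of a descent. The next lemma, a
version of Clarkson's method~\cite{Cla95}, confines all further work to a small
sample of the lists. It is proved in Section~\ref{sec:sample}.

\begin{lemma}
\label{lem:sample}
Let $\cL$ be a family of at most $L$ lists. Suppose that a procedure takes a
subfamily $\cR$ of at most $\lceil L^{1/3}\rceil$ lists and returns a set of
\emph{violators} in $\cL\setminus\cR$, and that only $L^{O(1)}$ different sets can
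be returned. With an expected $O(1)$ runs and $O(L)$ expected additional time we
can select nine runs with the following property: for any two lists of $\cL$, there
is a selected run in which neither is a violator.
\end{lemma}

\paragraph{Collecting One Endpoint.}
Let $\mu$ be the line of a live cut at a separator $s$, and suppose that $z$ is not
above $\mu$. Then we can compute the side of $z$. This is trivial if $\ell$ is
vertical, so suppose that it is not. If $\ell(s)\le\mu(s)$, then $\ell(s)<\tau(s)$
by Lemma~\ref{lem:nav}, and $z$ is on the right because $a^*<m$. If
$\ell(s)>\mu(s)$, then $z$ is on the side towards which $\ell-\mu$ decreases. We
call this the \emph{basic rule}.

We make one descent with the basic rule. As long as neither $p$ nor $q$ has been
collected, Lemma~\ref{lem:nav} shows that they are on the same side of $s$ and not
above $\mu$. The same is then true of $z$, so the rule is correct. Hence the
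collected family $\cL_1$ contains $p$ or $q$.

\paragraph{Collecting the Other Endpoint.}
Assume that $p$ is in a list of $\cL_1$. We describe a descent for $q$. Consider a
line $\mu$ of slope $a_\mu$ at a separator $s$, and suppose that all earlier moves
were correct and $q$ has not been collected. We use Lemma~\ref{lem:nav}.

If $a_\mu\notin J$, then $a_\mu>a^*$ and we move right. Suppose that $a_\mu\in J$.
If $z$ is above $\mu$, then $\tau-\mu$ decreases from $z_x$ to $q_x$, so $q$ is on
the right. If $z$ is not above $\mu$, then $q$ is on the side of $z$. So when the
basic rule says ``right'', we move right. In the remaining case the \emph{test
point} $(a,t)=(a_\mu,t(\mu))$ satisfies one of the following:
\begin{equation}
\label{eq:two}
\begin{aligned}
&a<a^*\text{ and }t\ge t^*,&&\text{and $q$ is on the left;}\\
&a>a^*\text{ and }t<t^*,&&\text{and $q$ is on the right.}
\end{aligned}
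\end{equation}

For a list $S$ and $a\in J$, let $r$ be the answer to $\ext(a)$ on $S$. Define
$f_S(a)=t_r(a)$ if $r$ exists and lies in $A$, and $f_S(a)=-\infty$ otherwise. By
the monotonicity of the functions $t_r$, if the answer is in $A$ for some slope,
then it is in $A$ for all larger slopes in $J$. So $f_S$ is non-decreasing.
Moreover
\begin{equation}
\label{eq:f}
f_S(a)\le t^*\quad\text{if }a<a^*,\qquad\qquad
f_S(a)\ge t^*\quad\text{if }a>a^*\text{ and }p\in S .
\end{equation}
The first inequality holds because $t_r(a)\le t_r(a^*)\le t^*$ for $r\in A$. The
second holds because $t_p(a)>t^*\ge t_r(a)$ for $r\notin A$.

For a sample $\cR\subseteq\cL_1$ let $F=\max_{S\in\cR}f_S$. Call $(a,t)$
\emph{high} if $t\ge F(a)$ and \emph{low} otherwise. The descent keeps a box
$[a^-,a^+]\times[t^-,t^+]$, initially the whole plane. Each test point is first
replaced by the nearest point $(a,t)$ of the box. If this point is high, we move
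left and set $(a^-,t^+)=(a,t)$. If it is low, we move right and set
$(a^+,t^-)=(a,t)$. The points to be classified therefore form a \emph{chain}: of any
two, one with a smaller abscissa does not have a smaller ordinate.

\begin{lemma}
\label{lem:chain}
The points of a chain of length $O(L)$, given one at a time, can be classified as
high or low in $O(L)$ total time.
\end{lemma}
The proof is in Section~\ref{sec:chain}. After the descent we define the violators
as the lists $S\in\cL_1$ with $f_S(a^-)>t^+$. If there was no high point, there are
no violators. We find them in $O(L+hQ)$ time using $\cD$. No list of $\cR$ is a
violator, since $(a^-,t^+)$ is high. The set of violators is determined by the
points above one line and by the position of its slope among the slopes of point
pairs. The lists hold $L^{O(1)}$ points, so there are $L^{O(1)}$ possible sets.

Suppose that the descent does not collect $q$. Until its first wrong move we have
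$a^-<a^*<a^+$ and $t^-<t^*\le t^+$, so moving a test point into the box
preserves~\eqref{eq:two}. By~\eqref{eq:f}, a point of the first kind
in~\eqref{eq:two} is always high. The first error is thus a point of the second
kind that is classified as high. From then on $a^->a^*$ and $t^+<t^*$.
By~\eqref{eq:f}, the list of $p$ is a violator. Lemma~\ref{lem:sample} therefore
gives nine descents, at least one of which collects $q$.

If $q$ is in a list of $\cL_1$, we search for $p$ in the same way. If
$a_\mu\notin J$ we move right, and otherwise we move left when the basic rule says
``left''. In the remaining case either $a>a^*$, $t\ge t^*$ and $p$ is on the right,
or $a<a^*$, $t<t^*$ and $p$ is on the left. We define $f_S$ by the answers outside
$A$. It is non-increasing, it is at most $t^*$ for $a>a^*$, and it is at least
$t^*$ for $a<a^*$ if $q\in S$. The preceding argument applies with the $a$-axis
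reversed and the two moves exchanged.

We run both searches. Their time bounds do not depend on which endpoint is in
$\cL_1$. Together with $\cL_1$, the eighteen selected descents give a family $\cL_2$
of $O(h)\le L$ lists that contains both $p$ and $q$.

\paragraph{Finding the Edge.}
Given a sample $\cR\subseteq\cL_2$, let $P'$ consist of $e$, $e'$ and the points in
the lists of $\cR$. We compute the edge $p'q'$ that answers our query for $P'$. Let
$\tau'$ be its line and $a'$ its slope.

We simulate the transparent $\ext$ query on $P'$ for an unspecified slope in an open
interval $I$, initially $J$. When the query compares the slope with a number
$a\in I$, we compute $\ext(a)$ on $P'$. If the answer is in $A$, then $a'\le a$, and
otherwise $a'\ge a$. We shrink $I$ accordingly, so $a'$ stays in its closure. The
simulation returns a point that is extreme for all slopes in $I$. By continuity it
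lies on $\tau'$, so it is $p'$ or $q'$. The other endpoint is found by $\tang$
queries on the sample. The time is $O((L^{1/3}\log^2L)^2)=O(L)$.

The violators are the lists of $\cL_2$ that have a point above $\tau'$. Again we
find them in $O(L+hQ)$ time, none is in $\cR$, and there are $L^{O(1)}$ possible
sets. By Lemma~\ref{lem:sample}, in one of nine selected runs neither $p$ nor $q$ is
above $\tau'$. In this run $a'>a^*$ would give
\[
t^*<t_p(a')\le t(\tau')=t_{q'}(a')\le t_{q'}(a^*)\le t^*,
\]
which is impossible. Exchanging the two edges excludes $a'<a^*$. So the two lines are
parallel and neither is above the other. Hence $p'q'=pq$. We recognize this run by
an $\ext$ query on $P$.

This proves the bound $O(L+hQ)$. Finally we choose $\cD$. The structure of Brodal
and Jacob~\cite[Theorem~1 of the full version]{BJ02} takes linear space. On $m$
points it has $O(\log m)$ amortized update time and answers extreme-point, tangent
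and neighbor queries in $O(\log m)$ time. A neighbor query enforces our rule for
ties. With this choice $hQ=O(L)$, and by Lemma~\ref{lem:red} an update takes
$O(L+h\log K)=O(L)$ amortized time. The choices of Section~\ref{sec:worst} give the
second part of the following theorem.

\begin{theorem}
\label{thm:stab}
There is an $O(n)$-space data structure with deterministic $O(\log n)$ amortized
update time that answers $\ext$ and $\tang$ queries in $O(\log n)$ worst-case time
and $\stab$ queries in $O(\log n)$ expected time. Moreover, each structure of
Theorem~\ref{thm:worst} can answer $\stab$ queries in expected time equal to its
query bound, with the same worst-case update time and space.
\end{theorem}

\newpage
\appendix
\renewcommand\thesection{A.\arabic{section}}

\section{Lowering the Largest Variable}
\label{sec:game}
Lemma~\ref{lem:game} is a variant of known bounds~\cite{DS87,LO88,Adler03}; we
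include a proof. Regard the variables as $N$ slots, with value $0$ in unused slots.
Let $\Phi=\sum 2^{x}$, summed over all slots. We claim that $\Phi\le4N$ after every
step.

Let $m$ be the maximum after the increases of a step. These increases raise $\Phi$
by at most $2^m\ln2<\frac34\,2^m$. If $m\ge2$, the rest of the step lowers $\Phi$ by
at least $\frac34\,2^m$. If $m<2$, then $\Phi\le4N$ directly. So all values are at
most $L+2$ between steps, and at most $L+3$ during a step.

\section{Approximate Counting in a List}
\label{sec:summary}
A \emph{cell} is a relatively open simplex of dimension at most two. A line
\emph{crosses} a cell if it meets the cell without containing it. We use the
following result of Matou\v{s}ek~\cite[Theorem~4.7]{Mat92}. Given $m$ points in the
plane and an integer $\sigma$ with $\sqrt m\le\sigma<m$, we can divide the points
into classes of size between $\sigma$ and $2\sigma$, each contained in a cell, so
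that every line crosses $O(\sqrt{m/\sigma})$ cells. The algorithm is deterministic
and takes $O(m\log(2m/\sigma))$ time.

\begin{lemma}
\label{lem:summary}
Let $\eta=k/L^{17}$ and $\kappa\ge120$. A list $S$ of at most $K$ points can be kept
divided into at most $\eta$ \emph{loose} points and $O(L^{74})$ classes. Each class
has a counter and is contained in a cell. The classes whose cells are crossed by any
one line hold at most $\eta$ points. Updates take $O(\log L)$ worst-case time, and
the space is $O(|S|+k)$.
\end{lemma}
\begin{proof}
Let $\beta=\lfloor\eta/2\rfloor$ and $\sigma=\lceil\beta/L^{50}\rceil\ge\sqrt\beta$.
An inserted point is loose. Every $\beta$ consecutive insertions form a block.
During the next $\beta$ insertions we partition a copy of the block and then move
its surviving points into their classes. A block with at most $\sigma$ surviving
points forms one class. This takes $O(\log L)$ time per insertion, and at most
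$2\beta$ points are loose. A deletion unlinks the point and adjusts a counter; the
cells do not change.

By incremental global rebuilding~\cite{Ov83}, the copy in use has received
$O(1+|S|)$ insertions. So there are $O(K/\beta)=O(L^{24})$ blocks, each with at most
$L^{50}$ classes. In one block, the classes crossed by a line hold
$O(L^{25}\sigma)=O(\beta/L^{25})$ points. The total over all blocks is
$O(\beta/L)\le\eta$.
\end{proof}

\section{Counting Fresh Points}
\label{sec:count}
Let $u$ and $s$ be as in Lemma~\ref{lem:cut}, and let $X$ be the part of the slab of
$u$ on one side of $s$. Write a line $\lambda$ as $y=a(x-s)+b$. Let
$\varphi_X(a,b)$ be the number of points in $X$ that are above $\lambda$ and fresh
for $u$.

\begin{lemma}
\label{lem:count}
There is a procedure that either returns $\varphi_X(a,b)$ with additive error at most
$k/4$, or correctly reports that $\varphi_X(a,b)>11k$. It takes time $T\le L^{c_2}$,
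where $c_2$ does not depend on $\kappa$. It accesses $(a,b)$ only through the signs of
affine functions. If it returns a value $O(k)$, the counted points can be reported in
$O(T+k\log L)$ time.
\end{lemma}
\begin{proof}
We visit nodes level by level, starting with the children of $u$ in $X$. In a visited
internal node $w$ we examine one live cut at each separator $s'$.
\begin{itemize}
\item If it is a side cut, we call that side \emph{covered}.
\item If it is a line cut with line $\mu$ and $\lambda(s')\ge\mu(s')$, then
$\lambda\ge\mu$ on one side of $s'$. We call that side covered.
\item If it is a line cut with $\lambda(s')<\mu(s')$, we call $s'$ \emph{branching}.
Then $\lambda<\mu$ on one side of $s'$, so at least $3k$ witnesses of the cut are
above $\lambda$.
\end{itemize}
By (I1), $S_w$ contains every point of $\oP$ in the slab of $w$ that is above
$\lambda$ and on a covered side. We visit the children of $w$ that are on no covered
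side. They are consecutive, and every separator between two of them is branching.

The cuts examined on one level have disjoint sets of witnesses, all in $X$. If a
level has more than $L^7$ branching separators, then more than $3kL^7=3K/2$ points of
$\oP\cap X$ are above $\lambda$. At most $K$ of them are not fresh for $u$, so we stop
and report $\varphi_X>11k$. Otherwise the number of visited nodes grows by at most
$L^7$ per level. We then visit at most $h(2d+hL^7)+1\le L^9$ lists.

For a visited node $w$, let $X_w$ be its slab minus the slabs of its visited children.
The sets $X_w$ partition $X$, and every point of $\oP\cap X_w$ above $\lambda$ is in
$S_w$. Let $\Gamma_w$ be the part of $X_w$ that is above $\lambda$ and outside all
cuts of $u$. Then
\[
\varphi_X(a,b)=\sum_w|S_w\cap\Gamma_w| .
\]
The region $\Gamma_w$ is defined by at most $L^7+5$ lines. A cell crossed by none of
them is entirely inside or entirely outside $\Gamma_w$. We fix one point in each cell,
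and add up the counters of the classes of $S_w$ whose fixed points are in $\Gamma_w$.
Only loose points and crossed classes cause an error. The total error is at most
$L^9(L^7+6)\eta\le k/4$.

The numbers of nodes, separators, classes and cuts involved are bounded by powers of
$L$ that do not depend on $\kappa$. The line $\lambda$ is only compared with fixed
points and fixed slopes.

To report the points, we output the uncrossed classes inside each $\Gamma_w$, and we
test the loose points and the points of crossed classes one by one. There are at most
$k/4$ such tests. The complement of the cuts of $u$ is a convex region with at most
$L^7$ edges. We compute it once, and each test then takes $O(\log L)$ time.
\end{proof}

\section{Constructing a Cut}
\label{sec:cut}
In this section we prove Lemma~\ref{lem:cut}.

\paragraph{Parametric Search.}
We use the following form of Megiddo's method~\cite{Meg83}. Suppose that a procedure
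takes time $T$ and accesses a real parameter $\xi$ only through comparisons. Suppose
that for some unknown $\xi^*$, every run either succeeds or correctly reports one of
$\xi<\xi^*$ and $\xi>\xi^*$. Then a successful parameter can be found in $O(T^2)$ time.

Indeed, we simulate the run on $\xi^*$, which must succeed. We resolve a comparison
with a number by running the procedure on that number, and we stop if this run
succeeds. If none does, we end with an open interval of parameters that all behave like
$\xi^*$. We take its midpoint. If it is unbounded, we take a point at distance one from
its endpoint, or $0$ if it has no endpoint.

\paragraph{Side Cuts.}
We apply Lemma~\ref{lem:count} to both sides of $s$, with a horizontal line below
everything that it is compared with. If one estimate is at most $11k$, that side has at
most $12k$ fresh points, and we return it. From now on both sides have more than $10k$
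fresh points.

\paragraph{Fixed Slope.}
Fix a slope $a$ and a side $X$. Let $v_X^j(a)$ be the $j$-th largest value of
$y-a(x-s)$ over the fresh points in $X$. For $j\in\{8k,10k\}$ we find a number $b_j$
with $|\varphi_X(a,b_j)-j|<k$.

We run Lemma~\ref{lem:count} on $b$ and declare success if the estimate is within $k/2$
of $j$. If the estimate is larger, or if $\varphi_X>11k$ is reported, then
$\varphi_X>j$ and so $b<v_X^j(a)$. If the estimate is smaller, then $\varphi_X<j-2$. A
line contains at most two points of $\oP$, so in this case $b>v_X^j(a)$. Parametric
search gives $b_j$ in $O(T^2)$ time.

Let $I_X(a)=[b_{10k},b_{8k}]$. Since $\varphi_X$ is non-increasing in $b$, every
$b\in I_X(a)$ satisfies $7k<\varphi_X(a,b)<11k$. Since
$\varphi_X(a,b_{8k})<9k<\varphi_X(a,b_{10k})$, the interval contains $v_X^{9k}(a)$.

\paragraph{Finding the Slope.}
Let $X$ be the left side and $Y$ the right side. The function $v_X^{9k}$ is continuous
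and non-decreasing. The function $v_Y^{9k}$ is continuous and decreases strictly from
$+\infty$ to $-\infty$. So they agree at exactly one slope $a_0$.

Given $a$, we compute $I_X(a)$ and $I_Y(a)$. If they intersect, any common point $b$
gives the required line, and we succeed. Otherwise their order is the order of
$v_X^{9k}(a)$ and $v_Y^{9k}(a)$, which tells us whether $a<a_0$ or $a>a_0$. Every value
of $b$ used in this computation is an affine function of $a$. So every test that
depends on $a$ is a comparison of $a$ with a number. A second parametric search finds
the line in $O(T^4)$ time, and Lemma~\ref{lem:count} reports its fresh points.

We now fix an integer $\kappa\ge\max(120,4c_2)$. Then $T^4\le k$, and the total time is
$O(k\log L)$.

\section{Sampling Lists}
\label{sec:sample}
We prove Lemma~\ref{lem:sample}. Each list starts with weight $1$. For each run we draw
$\lceil L^{1/3}\rceil$ lists independently, with probabilities proportional to the
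weights. This takes $O(L)$ time. We select the run if its violators have at most an
$L^{-1/4}$ fraction of the total weight. In that case we multiply their weights by
$\lfloor L^{1/4}\rfloor$. We stop after nine selected runs.

A fixed set with a larger fraction of the weight is missed by the sample with
probability at most $\exp(-L^{1/12})$. The violators are always missed by the sample,
and there are $L^{O(1)}$ possible sets. So a run is selected with probability at least
$1/2$, and the expected number of runs is $O(1)$.

A selected run at most doubles the total weight, so the final total is at most $2^9L$.
Suppose that in every selected run one of two fixed lists is a violator. Then one of
them is a violator five times. Its weight is at least
$\lfloor L^{1/4}\rfloor^5>2^9L$, a contradiction.

\section{Classifying a Chain of Points}
\label{sec:chain}
We prove Lemma~\ref{lem:chain}. As in the bridge search of~\cite{OvL81}, we run two
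searches together, so that every comparison advances one of them.

Using the transparent structures, $F(a)$ is evaluated in time $E=O(L^{1/3}\log^2L)$.
The evaluation accesses $a$ only through comparisons. It ends with a point $r$ such
that $F(a)=t_r(a)$, or with the answer $-\infty$. We keep an open interval
$(\alpha,\omega)$, initially $J$, and a suspended evaluation that is valid for all $a$
in this interval. The invariant is that every future point of the chain with abscissa
at most $\alpha$ is high, and every future point with abscissa at least $\omega$ is
low.

If the evaluation has finished, we know $F$ on $(\alpha,\omega)$ and classify each point
in $O(1)$ time. Otherwise we advance it until it compares $a$ with a number
$a_1\in(\alpha,\omega)$, and we compute $t_1=F(a_1)$ once. Let $(a,t)$ be the current
point. If $a\notin(\alpha,\omega)$, the invariant classifies it. Otherwise there are
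four cases, and we use that $F$ is non-decreasing.
\begin{enumerate}
\item If $a\le a_1$ and $t\ge t_1$, the point is high.
\item If $a\ge a_1$ and $t<t_1$, the point is low.
\item If $a>a_1$ and $t\ge t_1$, every point of the chain with abscissa at most $a_1$
has ordinate at least $t\ge t_1$, and so is high. We set $\alpha=a_1$.
\item If $a<a_1$ and $t<t_1$, every point of the chain with abscissa at least $a_1$ has
ordinate at most $t<t_1$, and so is low. We set $\omega=a_1$.
\end{enumerate}
In the last two cases the pending comparison is resolved. We resume the evaluation and
repeat with the same point. These cases occur at most $E$ times and cost $O(E)$ time
each. All other work is $O(1)$ per point. The total time is $O(L+E^2)=O(L)$.

\end{document}
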